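\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\supp}{\operatorname{supp}}
\newcommand{\vn}{\operatorname{VN}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\hh}{\mathrm{h}}
\newcommand{\eh}{\mathrm{eh}}
\newcommand{\ah}{A_{\hh}}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\bb}[1]{\mathbb{#1}}

\begin{document}

\title[Transference of spectral synthesis]{Transference of spectral synthesis and the approximation property}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $E$ be a closed subset of a locally compact group $G$ and let $E^{\sharp}=\{(s,t): st\in E\}$.
We determine which implications hold between spectral synthesis and local spectral synthesis of $E$ in $A(G)$ and of $E^{\sharp}$ in $A(G)\otimes_{\hh}A(G)$.
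The two local properties are always equivalent, and synthesis always passes from $E^{\sharp}$ to $E$.
It passes from $E$ to $E^{\sharp}$ if $E$ is compact or $G$ has the approximation property of Haagerup and Kraus, but we construct a group for which this implication fails.
We also exhibit a compact group $K$ such that a countable discrete group $\Gamma$ has the approximation property if and only if local synthesis implies synthesis in $A(\Gamma\times K)$.
In particular, the Fourier algebra of $\mathrm{SL}_3(\bb Z)\times K$ fails Ditkin's condition at infinity and has no approximate identity.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{s_intro}

Since the work of N. Varopoulos \cite{var} and W. Arveson \cite{a}, problems of spectral synthesis on a group have often been studied by converting them into problems about functions of two variables.
For example, extending the compact case treated in \cite{st}, J. Ludwig and L. Turowska \cite{lt} showed that a closed subset $E$ of a second countable locally compact group $G$ satisfies local spectral synthesis for the Fourier algebra $A(G)$ precisely when $\{(s,t): ts^{-1}\in E\}$ satisfies operator synthesis.

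M. Alaghmandan, I. G. Todorov and L. Turowska \cite{att} took up the corresponding problem for the algebra $\ah(G)=A(G)\otimes_{\hh}A(G)$, whose dual is the space of normal completely bounded $\vn(G)'$-bimodule maps, and for the set
$$E^{\sharp}=\{(s,t)\in G\times G: st\in E\}.$$
They proved that synthesis of $E^{\sharp}$ implies local synthesis of $E$, and that it implies synthesis of $E$ if $A(G)$ has an approximate identity \cite[Theorem 4.6]{att}.
They obtained the converse for Moore groups, that is, groups with only finite dimensional irreducible representations \cite[Theorem 4.11]{att}.
This hypothesis excludes the Heisenberg group, the $ax+b$ group and every non-amenable group.
The special case $E=\{e\}$ was treated in \cite{att} for weakly amenable groups, through a description of the maps supported on the antidiagonal, and weak amenability was removed from that description in \cite{att2}.
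A transference theorem for multidimensional Fourier algebras of compact groups appears in \cite{ks}.
For general $E$, we know of no earlier result that goes beyond Moore groups.

In this paper we settle the problem. We show that, for every locally compact group $G$ and every closed set $E\subseteq G$,
\begin{equation}\label{eq_main}
\begin{array}{ccc}
E^{\sharp}\mbox{ satisfies synthesis} & \Longrightarrow & E\mbox{ satisfies synthesis}\\
\Downarrow & & \Downarrow\\
E^{\sharp}\mbox{ satisfies local synthesis} & \Longleftrightarrow & E\mbox{ satisfies local synthesis}.
\end{array}
\end{equation}
All four conditions are equivalent if $E$ is compact, or if $G$ has the approximation property (AP) of U. Haagerup and J. Kraus \cite{hk}, as all weakly amenable groups do.
One would naturally expect the top arrow to be reversible for every group.
We prove that it is not, and that no implication other than those given by (\ref{eq_main}) holds in general.

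The right hand arrow is tied to a question that goes back to P. Eymard \cite{eymard}: does $A(G)$ always satisfy \emph{Ditkin's condition at infinity}, that is, does $\phi\in\overline{\phi A(G)}$ hold for all $\phi\in A(G)$?
This question, and that of the existence of a possibly unbounded approximate identity in $A(G)$, are recorded as open in \cite[Remark 5.2]{aek}.
We answer both in the negative.
(The failure of the Banach space approximation property for $C_r^*(\mathrm{SL}_3(\bb Z))$, a different statement that we do not use, is the subject of the recent preprint \cite{sl3}.)

We now describe the contents of the sections.
Notation and quoted results are gathered in Section \ref{s_prel}.
In Section \ref{s_tr} we prove the positive results (Theorem \ref{th_tr}).
We regularise a function along the fibres of the multiplication map, as in \cite{att}, but replace its expansion over irreducible representations by an integral formula valid on any group.

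In Section \ref{s_ap} we show that the AP is the right hypothesis.
For a fixed profinite group $K$ and any countable discrete group $\Gamma$, the four conditions in (\ref{eq_main}) agree on $\Gamma\times K$ if and only if $\Gamma$ has the AP (Theorem \ref{th_ap}).
The main tool is a finite version of the normal derivative in L. Schwartz's counterexample \cite{schwartz}, built from Riesz products with a small parameter of the kind used by S. Drury \cite{drury}.

Sections \ref{s_gr} and \ref{s_fail} contain the construction of a set of synthesis $E$ for which $E^{\sharp}$ fails synthesis (Theorem \ref{th_fail}).
In Section \ref{s_gr} we attach a group to a bipartite graph and prove a norm estimate modelled on the free group inequalities of \cite{hp} and \cite{buch}.
In Section \ref{s_fail} we specify the graph and use a telescoping argument in the tradition of P. Enflo \cite{enflo} and of V. Lafforgue and M. de la Salle \cite{lds}.

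\section{Preliminaries}\label{s_prel}

Let $G$ be a locally compact group with left Haar measure. Compact groups carry normalised Haar measure, and discrete groups carry counting measure.
We write $\lambda$ for the left regular representation, $\vn(G)=A(G)^*$ for the group von Neumann algebra, and $A_c(G)$ for the dense ideal of compactly supported functions in $A(G)$; see \cite{eymard}.
The norms of a multiplier and of a completely bounded multiplier $\psi$ of $A(G)$ are denoted by $\|\psi\|_{\rm m}$ and $\|\psi\|_{\rm cbm}$, and the dual action on $\vn(G)$ by $T\mapsto\psi\cdot T$.
We have $\|\psi\|_{\rm m}\le\|\psi\|_{\rm cbm}\le\|\psi\|_A$ for $\psi\in A(G)$.
The indicator function of a set $X$ is denoted by $1_X$; if $X$ is a coset of a compact open subgroup then $\|1_X\|_A=1$.
If $L$ is a compact abelian group, then $A(G\times L)$ consists of the sums
\begin{equation}\label{eq_l1}
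h=\sum_{\chi\in\widehat L}h_\chi\otimes\chi, \quad\mbox{where } h_\chi\in A(G)\mbox{ and } \|h\|_A=\sum_{\chi\in\widehat L}\|h_\chi\|_A<\infty.
\end{equation}

The space $M^{\rm cb}A(G)$ of completely bounded multipliers is the dual of the completion $Q(G)$ of $L^1(G)$ in the norm
$\|\omega\|_Q=\sup\{|\int\omega\psi| : \|\psi\|_{\rm cbm}\le1\}$.
The group $G$ has the \emph{AP} if the constant function $1$ lies in the weak* closure of $A(G)$.
In this case, by \cite[Proposition 1.7 and Theorem 1.9]{hk}, there is a net $(\psi_\alpha)\subseteq A_c(G)$ such that, for every von Neumann algebra $\cl N$,
\begin{equation}\label{eq_ap}
\psi_\alpha\cdot T\to T \ \mbox{ in the weak* topology}, \qquad T\in\vn(G)\bar\otimes\cl N,
\end{equation}
where $\psi_\alpha$ acts on the first factor.
The AP is preserved by group extensions \cite[Theorem 1.15]{hk}.

The dual of $\ah(G)$ is $\vn_{\eh}(G)=\vn(G)\otimes_{\eh}\vn(G)$.
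It consists of the weak* convergent sums $A\odot B=\sum_j a_j\otimes b_j$, where $A=(a_j)$ is a bounded row and $B=(b_j)$ is a bounded column over $\vn(G)$.
The norm is the infimum of $\|\sum_j a_ja_j^*\|^{1/2}\|\sum_j b_j^*b_j\|^{1/2}$ over such representations.
We will use the following facts.

\smallskip

(F1) $\ah(G)$ is a regular semisimple Banach algebra of continuous functions on its spectrum $G\times G$, and its compactly supported elements are dense \cite[Proposition 3.2]{att}.

(F2) Let $A_{\eh}(G)$ be the space of separately weak* continuous, multiplicatively bounded bilinear forms on $\vn(G)$.
Such a form $\omega$ is determined by, and identified with, the function $(s,t)\mapsto\omega(\lambda_s,\lambda_t)$, and $\ah(G)\subseteq A_{\eh}(G)$ isometrically; see \cite{er} and \cite[Section 3]{att}.

(F3) If $\phi\in A(G)$, then the function $m_*(\phi)(s,t)=\phi(st)$ is a multiplier of $\ah(G)$; see \cite{daws} and \cite[Theorem 3.14]{att}.

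(F4) For $w\in\ah(G)$ and $r\in G$, set $w_r(s,t)=w(sr,r^{-1}t)$ and $\hat w_r(t)=w(r,r^{-1}t)$.
Then $r\mapsto w_r$ and $r\mapsto\hat w_r$ are continuous maps into $\ah(G)$ and $A(G)$, respectively, and $\|\hat w_r\|_A\le\|w\|_{\hh}$ \cite[Lemma 4.3]{att}.

\smallskip

For a closed subset $E$ of the spectrum of $A(G)$ or of $\ah(G)$, let $I(E)$ be the ideal of functions vanishing on $E$, and $I^c(E)$ the set of its compactly supported elements.
Let $J(E)$ be the closure of the set of functions with compact support disjoint from $E$.
Then $E$ is a set of \emph{spectral synthesis} if $I(E)=J(E)$, and of \emph{local spectral synthesis} if $I^c(E)\subseteq J(E)$.
A clopen set $E$ is always a set of local spectral synthesis, since a function vanishing on $E$ has support disjoint from $E$.

\section{Transference for arbitrary groups}\label{s_tr}

Throughout this section, $G$ is a locally compact group and $E\subseteq G$ is closed.
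For $\psi,\phi\in A(G)$, let
$$\Psi(\psi,\phi)(s,t)=\psi(s)\phi(st),\qquad s,t\in G.$$

\begin{lemma}\label{l_Psi}
We have $\Psi(\psi,\phi)\in\ah(G)$ and $\|\Psi(\psi,\phi)\|_{\hh}\le\|\psi\|_A\|\phi\|_A$.
If $\phi\in J(E)$ then $\Psi(\psi,\phi)\in J(E^{\sharp})$.
\end{lemma}
\begin{proof}
The function $\Psi(\psi,\phi)$ corresponds to the bilinear form $(a,b)\mapsto\langle(\psi\cdot a)b,\phi\rangle$.
Thus, $\Psi$ is a contractive bilinear map into $A_{\eh}(G)$.
If $\psi,\phi\in A_c(G)$, choose $\psi'\in A_c(G)$ equal to $1$ on $(\supp\psi)^{-1}\supp\phi$.
Then $\Psi(\psi,\phi)=m_*(\phi)(\psi\otimes\psi')$ is, by (F3), a compactly supported element of $\ah(G)$, and its support lies in $(\supp\phi)^{\sharp}$.
Both claims now follow from (F2) by approximation.
\end{proof}

For $g\in A(G)$ and $r\in G$, let $g^r(s)=g(s^{-1}r)$.
This is a left translate of the element $s\mapsto g(s^{-1})$ of $A(G)$, so $r\mapsto g^r$ is a continuous map into $A(G)$.

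\begin{lemma}\label{l_int}
If $w\in\ah(G)$ is compactly supported and $g\in A_c(G)$, then
$$\int_G g(r)w_r\,dr=\int_G\Psi(g^r,\hat w_r)\,dr,$$
where both sides are Bochner integrals in $\ah(G)$.
\end{lemma}
\begin{proof}
Both integrands vanish outside a compact set, and are continuous by (F4) and Lemma \ref{l_Psi}.
It hence suffices to compare the values at a point $(s,t)$. By left invariance,
$$\int_G g(r)w(sr,r^{-1}t)\,dr=\int_G g(s^{-1}r)w(r,r^{-1}st)\,dr=\int_G g^r(s)\hat w_r(st)\,dr.\qedhere$$
\end{proof}

\begin{theorem}\label{th_tr}
Let $G$ be a locally compact group and $E\subseteq G$ be closed. Consider the conditions:

(i) \ \ $E^{\sharp}$ is a set of spectral synthesis for $\ah(G)$;

(ii) \ $E$ is a set of spectral synthesis for $A(G)$;

(iii) $E$ is a set of local spectral synthesis for $A(G)$;

(iv) $E^{\sharp}$ is a set of local spectral synthesis for $\ah(G)$.

\noindent Then (i)$\Rightarrow$(ii)$\Rightarrow$(iii)$\Leftrightarrow$(iv).
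If $G$ has the AP, or if $E$ is compact, then the four conditions are equivalent.
\end{theorem}
\begin{proof}
The implication (ii)$\Rightarrow$(iii) is trivial.

(i)$\Rightarrow$(ii) and (iv)$\Rightarrow$(iii)
Fix $\psi\in A_c(G)$ with $\psi(e)=1$, let $\phi\in I(E)$ (resp. $\phi\in I^c(E)$), and set $w=\Psi(\psi,\phi)$.
Then $w$ lies in $I(E^{\sharp})$ (resp. $I^c(E^{\sharp})$), and hence in $J(E^{\sharp})$.
The contraction $v\mapsto\hat v_e$ maps $J(E^{\sharp})$ into $J(E)$, and so $\phi=\hat w_e\in J(E)$.

(iii)$\Rightarrow$(iv)
Let $w\in I^c(E^{\sharp})$. Then $\hat w_r\in I^c(E)\subseteq J(E)$ for every $r\in G$.
By Lemmas \ref{l_Psi} and \ref{l_int}, $\int g(r)w_r\,dr\in J(E^{\sharp})$ for all $g\in A_c(G)$.
Take $g\ge0$ with integral $1$ and let its support shrink to $\{e\}$.
By (F4), the integrals converge to $w$; thus, $w\in J(E^{\sharp})$.

For the rest of the proof, assume (iv) and let $w\in I(E^{\sharp})$. We show that $w\in J(E^{\sharp})$ under either of the additional hypotheses.

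\smallskip

\noindent{\it Case 1.} $G$ has the AP.
Let $(\psi_\alpha)$ be as in (\ref{eq_ap}), $v\in\ah(G)$ and $A\odot B\in\vn_{\eh}(G)$.
The functional $A'\mapsto\langle A'\odot B,v\rangle$ on the space of bounded rows is weak* continuous.
Indeed, this is clear if $v=\phi_1\otimes\phi_2$, because the family $(\langle b_j,\phi_2\rangle)_j$ is square summable, and the general case follows by taking linear combinations and norm limits.
Therefore
$$\langle A\odot B,(\psi_\alpha\otimes1)v\rangle=\langle(\psi_\alpha\cdot A)\odot B,v\rangle\to\langle A\odot B,v\rangle.$$
Thus, $(\psi_\alpha\otimes1)v\to v$ weakly; similarly, $(1\otimes\psi_\alpha)v\to v$ weakly.
By (iv), $(\psi_\alpha\otimes\psi_\beta)w\in J(E^{\sharp})$ for all $\alpha,\beta$.
Since $J(E^{\sharp})$ is weakly closed, passing to the limit in $\alpha$ and then in $\beta$ gives $w\in J(E^{\sharp})$.

\smallskip

\noindent{\it Case 2.} $E$ is compact.
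Let $O$ be a compact neighbourhood of $E$.
Choose real-valued $\xi,\eta\in A_c(G)$ with $\int\xi=1$ and $\eta=1$ on $O\supp\xi$.
Then $\phi(s)=(\lambda_s\xi,\eta)$ equals $1$ on $O$.
For a compact set $C\subseteq G$, let $M_C$ be the operator of multiplication by $1_C$ and set
$$v_C(s,t)=(\lambda_sM_C\lambda_t\xi,\eta)=\int_C\eta(sr)\xi^r(t)\,dr.$$
The last expression exhibits $v_C$ as a Bochner integral in $\ah(G)$ and shows that it has compact support.
The middle one, together with (F2), gives $\|v_C\|_{\hh}\le\|\xi\|_2\|\eta\|_2$.
Moreover, $v_C(s,t)=\phi(st)$ whenever $t\supp\xi\subseteq C$.
Hence, as $C$ increases, $v_Cv\to m_*(\phi)v$ for every compactly supported $v$, and therefore for every $v\in\ah(G)$.
By (iv), $v_Cw\in J(E^{\sharp})$, and so $m_*(\phi)w\in J(E^{\sharp})$.
Finally, the multiplier $1-m_*(\phi)$ vanishes on the neighbourhood $O^{\sharp}$ of $E^{\sharp}$, so (F1) yields $(1-m_*(\phi))w\in J(E^{\sharp})$.
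\end{proof}

\section{Synthesis at infinity and the approximation property}\label{s_ap}

From now on, $\bb Z_3$ is the group of cube roots of unity and $L=\bb Z_3^{\bb N}$.
For $h\in A(L)$, we write $h=\sum_{\chi}h_\chi\chi$, so that $\|h\|_A=\sum_\chi|h_\chi|$.
The following lemma underlies both of our counterexamples. It converts a cancellation in a sum of products into a statement about the zero set of a single function.

\begin{lemma}\label{l_riesz}
Let $Z$ be a set and let $u_i:Z\to\bb Q$ and $w_i:Z\to\bb R$, $i\in\bb N$, be finitely supported functions.
Suppose that each $z\in Z$ lies in only finitely many of their supports, and that
$$\sum_i u_i(z)w_i(z)=0,\qquad z\in Z.$$
Let $\epsilon_z>0$, $z\in Z$.
Then there exist pairwise disjoint non-empty finite sets $X_i\subseteq\widehat L$ such that, with $f_i=|X_i|^{-1}\sum_{\chi\in X_i}\chi$, we have
$$\Big|\sum_i u_i(z)\sum_{\chi\in X_i}h_\chi\Big|\le\epsilon_z\|h\|_A$$
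whenever $z\in Z$ and $h\in A(L)$ vanishes on the zero set of $\sum_i w_i(z)f_i$.
\end{lemma}
\begin{proof}
Let $r\in[-\frac12,\frac12]$ be rational and set $p=\frac23(1-r)\in[\frac13,1]$.
If $pn$ is an integer, let $\sigma_{n,r}$ be the uniform probability measure on the set of $l\in\bb Z_3^n$ with exactly $pn$ coordinates different from $1$.
On this set, $\frac1n\sum_j\re l_j=r$.
Let $|\chi|$ be the number of coordinates on which a character $\chi$ of $\bb Z_3^n$ depends.
With the convention $0^0=1$, we claim that
\begin{equation}\label{eq_riesz}
\max_\chi\Big|\int\chi\,d\sigma_{n,r}-r^{|\chi|}\Big|\to0\quad\mbox{ as } n\to\infty \mbox{ with } pn\in\bb Z.
\end{equation}
Indeed, let $Y_q$ be the number of elements of $\{1,\dots,q\}$ that belong to a uniformly random subset of $\{1,\dots,n\}$ of size $pn$.
If $|\chi|=q$, then $\int\chi\,d\sigma_{n,r}=\bb E(-\frac12)^{Y_q}$.
For fixed $q$, the law of $Y_q$ tends to the binomial law with parameters $q$ and $p$, so this expectation tends to $(1-\frac32p)^q=r^q$.
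For all $q\ge q_0$, its modulus is at most $\bb E2^{-Y_{q_0}}$, which tends to $(1-\frac p2)^{q_0}\le(\frac56)^{q_0}$, while $|r|^q\le2^{-q_0}$.
This proves (\ref{eq_riesz}).

After multiplying, for each $z$, the numbers $u_i(z)$ and $\epsilon_z$ by a common positive rational, we may assume that $|u_i(z)|\le1$.
Let $I_z$ be the finite set of all $i$ with $u_i(z)\ne0$ or $w_i(z)\neq0$, and fix a positive rational $\eta_z\le\min\{\frac12,\frac{\epsilon_z}{2}\}$.
Each $i$ belongs to only finitely many sets $I_z$.
We can hence choose $n_i$ so that, for all $z$ with $i\in I_z$ and for $r\in\{0,\eta_zu_i(z)\}$, the measure $\sigma_{n_i,r}$ is defined and the maximum in (\ref{eq_riesz}) is at most $\eta_z^2/(2|I_z|)$.
Write $L=\prod_i\bb Z_3^{n_i}$, and let $X_i$ consist of the $2n_i$ characters $l\mapsto l_j^{\pm1}$, where $j$ is a coordinate of the $i$-th factor.
Thus, $f_i$ is the mean of $\re l_j$ over these coordinates.

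Fix $z$ and put $\eta=\eta_z$ and $r_i=\eta u_i(z)$.
Let $\sigma$ (resp. $\sigma'$) be the product measure on $L$ whose $i$-th factor is $\sigma_{n_i,r_i}$ (resp. $\sigma_{n_i,0}$) if $i\in I_z$, and Haar measure otherwise.
Since $\sum_iw_i(z)r_i=0$, both measures are carried by the zero set of $\sum_iw_i(z)f_i$.
Hence $\tau=\eta^{-1}(\sigma-\sigma')$ annihilates every $h$ as in the statement.
Clearly, $\int1\,d\tau=0$.
For a non-trivial character $\chi=\prod_i\chi_i$, the choice of the $n_i$ gives
$$\Big|\int\chi\,d\tau-\eta^{-1}\prod_ir_i^{|\chi_i|}\Big|\le\eta.$$
The number $\eta^{-1}\prod_ir_i^{|\chi_i|}$ equals $u_i(z)$ if $\chi\in X_i$, and has modulus at most $\eta$ if $\sum_i|\chi_i|\ge2$.
Therefore
$$\Big|\sum_iu_i(z)\sum_{\chi\in X_i}h_\chi-\int h\,d\tau\Big|\le2\eta\|h\|_A\le\epsilon_z\|h\|_A.\qedhere$$
\end{proof}

Let $K_0=\prod_{d\in\bb N}{\rm Sym}(d)$ and $K=K_0\times L$.
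Let $\Gamma$ be a countable discrete group, and let $\cl S$ be the space of real-valued, locally constant, compactly supported functions on $G_0=\Gamma\times K_0$.
For a finitely supported function $\omega:\Gamma\to\bb R$, set
$$p(\omega)=\inf\sum_j\|\lambda(u_j)\|\|w_j\|_A,$$
where the infimum is over all finite decompositions $\omega\otimes1=\sum_ju_jw_j$ with $u_j,w_j\in\cl S$ and $u_j$ rational-valued.
The next lemma is a dual form of an argument of J. de Canni\`ere and U. Haagerup \cite[Theorem 1.6]{ch}.

\begin{lemma}\label{l_Q}
For every finitely supported $\omega:\Gamma\to\bb R$, we have $p(\omega)\le4\|\omega\|_Q$.
\end{lemma}
\begin{proof}
Clearly, $p$ is a seminorm.
By the Hahn-Banach Theorem, there is a function $\psi:\Gamma\to\bb R$ with $\sum\psi\omega=p(\omega)$ and $|\sum\psi\omega'|\le p(\omega')$ for all $\omega'$.
Let $u,w\in\cl S$, with $u$ rational-valued, and set $\omega'(g)=\int_{K_0}u(g,k)w(g,k)\,dk$.
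Then $\omega'\otimes1$ is the average of finitely many translates of $uw$ by elements of $K_0$, and so
$$|\langle\lambda(u),(\psi\otimes1)w\rangle|=\Big|\sum\psi\omega'\Big|\le p(\omega')\le\|\lambda(u)\|\|w\|_A.$$
By continuity, the outer inequality holds for all $u\in\cl S$.
Complex conjugation of functions preserves both norms, so it holds with an additional factor $4$ for $u,w\in\cl S+i\cl S$.
The latter space is dense in $A(G_0)$, and its image under $\lambda$ is a weak* dense *-subalgebra of $\vn(G_0)$.
By Kaplansky's Density Theorem, $\|\psi\otimes1\|_{\rm m}\le4$.
Now $\vn(G_0)$ has direct summands $M_n(\vn(\Gamma))$ with $n$ arbitrarily large, and $\psi\otimes1$ acts on each of them entrywise as $\psi$.
Thus, $\|\psi\|_{\rm cbm}\le4$ and $p(\omega)=\sum\psi\omega\le4\|\omega\|_Q$.
\end{proof}

\begin{theorem}\label{th_ap}
Let $\Gamma$ be a countable discrete group and $G=\Gamma\times K$. The following are equivalent:

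(a) $\Gamma$ has the AP;

(b) the four conditions of Theorem \ref{th_tr} are equivalent for every closed set $E\subseteq G$;

(c) $\phi\in\overline{\phi A(G)}$ for every $\phi\in A(G)$;

(d) every clopen subset of $G$ is a set of spectral synthesis for $A(G)$.
\end{theorem}
\begin{proof}
If (a) holds then $G$ has the AP. Hence (b) follows from Theorem \ref{th_tr}, and (c) follows from (\ref{eq_ap}), which gives $\psi_\alpha\phi\to\phi$ weakly.
Since clopen sets satisfy local spectral synthesis and $A_c(G)$ is dense in $A(G)$, each of (b) and (c) implies (d).

(d)$\Rightarrow$(a)
Suppose that $\Gamma$ fails the AP.
By the Hahn-Banach Theorem, some $\omega\in Q(\Gamma)$ annihilates $A(\Gamma)$ and satisfies $\langle1,\omega\rangle=1$.
Choose finitely supported functions $\nu_n$ with $\|\nu_n-\omega\|_Q\le2^{-n}$, $n\ge1$.
Testing against $\delta_g$ gives $|\nu_n(g)|\le2^{-n}$ for all $g\in\Gamma$.
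Enumerate $\Gamma$, let $D_n$ be the set of its first $n$ elements, and put
$$\mu_0=0,\qquad\mu_n=1_{\Gamma\setminus D_n}\re\nu_n\quad(n\ge1),\qquad\omega_n=\mu_{n+1}-\mu_n\quad(n\ge0).$$
Since $\|\mu_n-\re\nu_n\|_1\le n2^{-n}$ and conjugation preserves $\|\cdot\|_Q$, we have $\|\omega_n\|_Q=O(n2^{-n})$ as $n\to\infty$.
Moreover, $\omega_n$ vanishes on $D_n$, $\sum_n\omega_n=0$ pointwise, and $\sum_n\langle1,\omega_n\rangle=1$.

Using Lemma \ref{l_Q}, decompose $\omega_n\otimes1=\sum_ju_{n,j}w_{n,j}$ with
$\sum_j\|\lambda(u_{n,j})\|\|w_{n,j}\|_A\le4\|\omega_n\|_Q+2^{-n}$.
Multiply $u_{n,j}$ and $w_{n,j}$ by the indicator function of $(\Gamma\setminus D_n)\times K_0$.
This preserves the decomposition and increases each norm by a factor of at most $n+1$.
Discard the pairs with $u_{n,j}=0$, list the others as $(u_i,w_i)$, and rescale each pair by reciprocal rationals so that $\frac12\le\|\lambda(u_i)\|\le1$. Then
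$$M:=\sum_i\|w_i\|_A<\infty,\qquad\sum_iu_iw_i=0\ \mbox{ pointwise},\qquad\sum_i\int_{G_0}u_iw_i=1,$$
and each set $\{g\}\times K_0$ meets the supports of only finitely many of these functions.
We can therefore split each $\{g\}\times K_0$ into finitely many clopen sets on which all $u_i$ and $w_i$ are constant.
Let $Z$ be the resulting partition of $G_0$, and apply Lemma \ref{l_riesz} with numbers $\epsilon_z$ such that $\epsilon:=\sum_z\epsilon_z<1/M$.

The function $\phi=\sum_iw_i\otimes f_i$ belongs to $A(G)$, with $\|\phi\|_A\le M$.
It is locally constant, so its zero set $E$ is clopen.
By (\ref{eq_l1}), the formula
$$U(h)=\sum_i\sum_{\chi\in X_i}\int_{G_0}u_i(x)h_\chi(x)\,dx$$
defines a contractive functional on $A(G)$, and $U(\phi)=1$.
If $h\in I^c(E)$, then only finitely many $i$ contribute to $U(h)$.
For $x\in z\in Z$, the function $h(x,\cdot)$ has norm at most $\|h\|_A$ in $A(L)$ and vanishes on the zero set of $\sum_iw_i(z)f_i$.
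As each $z$ has measure at most $1$, Lemma \ref{l_riesz} gives
$$|U(h)|\le\sum_{z\in Z}\int_z\Big|\sum_iu_i(z)\sum_{\chi\in X_i}h_\chi(x)\Big|\,dx\le\epsilon\|h\|_A.$$
This inequality persists on $J(E)$, but fails for $\phi\in I(E)$. Thus, $E$ is not a set of spectral synthesis.
\end{proof}

\begin{corollary}\label{c_sl3}
Let $G=\mathrm{SL}_3(\bb Z)\times K$. Then $G$ contains a set of local spectral synthesis that is not a set of spectral synthesis.
The algebra $A(G)$ fails Ditkin's condition at infinity, and hence has no approximate identity, bounded or not.
\end{corollary}
\begin{proof}
By \cite[Theorem C]{lds}, $\mathrm{SL}_3(\bb Z)$ does not have the AP. Apply Theorem \ref{th_ap}.
\end{proof}

\section{Groups attached to bipartite graphs}\label{s_gr}

To separate conditions (i) and (ii) of Theorem \ref{th_tr}, we need a group without the AP in which operator norms can nevertheless be estimated.
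Fix a countable bipartite graph without multiple edges, with vertex set $V=V^0\sqcup V^1$ and edge set $S$.
The set $S(c)$ of edges at a vertex $c$ will be called a \emph{star}.
Suppose that, for each $c\in V$, we are given a finite group $F_c$ and a bijection $\iota_c:S(c)\to F_c$.

\begin{proposition}\label{p_group}
There exists a countable group $\Gamma$, containing $S$ as a subset and each $F_c$ as a subgroup, with the following properties:

(i) \ for each $c\in V$ there are $a_c,b_c\in\Gamma$ such that $x=a_c\iota_c(x)b_c$ for all $x\in S(c)$; in particular, $S(c)$ is a coset of a finite subgroup;

(ii) for every finitely supported family $(z_x)_{x\in S}$ of operators on a Hilbert space,
\begin{equation}\label{eq_H}
\Big\|\sum_{x\in S}\lambda_x\otimes z_x\Big\|\le\Big\|\sum_{x\in S}z_x^*z_x\Big\|^{\frac12}+\Big\|\sum_{x\in S}z_xz_x^*\Big\|^{\frac12}+2\sup_{c\in V}\Big\|\sum_{x\in S(c)}\lambda_x\otimes z_x\Big\|.
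\end{equation}
\end{proposition}
\begin{proof}
Let $\Gamma$ be the quotient of the free product of the groups $F_v$ and the free group on the letters $a_v,b_v$, $v\in V$, by the relations
\begin{equation}\label{eq_rel}
a_c\iota_c(x)b_c=a_d\iota_d(x)b_d,\qquad x=\{c,d\}\in S.
\end{equation}
Denote the common value by $\gamma_x$. We first identify $\Gamma$ with an amalgamated free product.
Below, $c$ ranges over $V^0$ and $d$ over $V^1$.

Let $\Lambda_0$ be the free product of the groups $F_c$ and the free group on the $a_d$, and let $\Lambda$ be the free product of $\Lambda_0$ and the free group on the $a_c$.
For $x=\{c,d\}$, let $y_x=a_d^{-1}a_c\iota_c(x)\in\Lambda$.
A non-empty reduced word in the $y_x$ has the form $g_0a_{c_1}^{\pm1}g_1\cdots a_{c_n}^{\pm1}g_n$ with $g_j\in\Lambda_0$.
Two consecutive letters $a_{c_j}^{\pm1}$ could cancel only inside a product $y_xy_{x'}^{-1}$ or $y_x^{-1}y_{x'}$, where $x=\{c,d\}$ and $x'=\{c,d'\}$ are distinct.
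There they are separated by $\iota_c(x)\iota_c(x')^{-1}$ or by $a_da_{d'}^{-1}$, and neither element is trivial.
Hence the word does not belong to $\Lambda_0$.
It follows that the $y_x$ freely generate a subgroup $H$ with $H\cap\Lambda_0=\{e\}$.

Similarly, let $\Lambda_0'$ be the free product of the groups $F_d$ and the free group on the $b_c$, and let $\Lambda'$ be the free product of $\Lambda_0'$ and the free group on the $b_d$.
The elements $y_x'=\iota_d(x)b_db_c^{-1}$ freely generate a subgroup of $\Lambda'$ that meets $\Lambda_0'$ trivially.
The relations (\ref{eq_rel}) read $y_x=y_x'$, and so $\Gamma=\Lambda*_H\Lambda'$.
By the normal form theorem \cite[Section I.1]{serre}, all the groups $F_v$ embed in $\Gamma$.
Moreover, $\gamma_x=(a_dy_x)b_c$ is a reduced word of length two.
It therefore determines the cosets $a_dH$ and $Hb_c$, which in turn determine $d$ and $c$.
We may thus identify $x$ with $\gamma_x$, and (i) holds.

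Let $Y$ be the set of elements of $\Gamma\setminus H$ whose reduced forms begin with a letter from $\Lambda\setminus H$, and let $Y'=\Gamma\setminus Y$.
Then $HY'=Y'$, while $gY'\subseteq Y$ for $g\in\Lambda\setminus H$ and $gY\subseteq Y'$ for $g\in\Lambda'\setminus H$.
Consequently, the sets $a_dY'$, $d\in V^1$, are pairwise disjoint, and so are the sets $b_c^{-1}Y$, $c\in V^0$.
Let $P_d$ and $Q_c$ be the projections of $\ell^2(\Gamma)$ onto $\ell^2(a_dY')$ and $\ell^2(b_c^{-1}Y)$, respectively.
If $x=\{c,d\}$ then $xb_c^{-1}Y'=a_dy_xY'=a_dY'$, that is, $\lambda_x(1-Q_c)=P_d\lambda_x$.

The relations (\ref{eq_rel}) are symmetric in $V^0$ and $V^1$.
Exchanging these classes, we obtain two further families $(P_c)_{c\in V^0}$ and $(Q_d)_{d\in V^1}$ of pairwise orthogonal projections in $\ell^\infty(\Gamma)$, with $\lambda_x(1-Q_d)=P_c\lambda_x$.
Expanding $\lambda_x\big((1-Q_c)+Q_c\big)\big((1-Q_d)+Q_d\big)$, we get
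$$\lambda_x=P_cP_d\lambda_x+\lambda_xQ_cQ_d+P_c\lambda_xQ_c+P_d\lambda_xQ_d,\qquad x=\{c,d\}.$$
Tensor with $z_x$ and sum over $x$.
The projections $P_cP_d$ belonging to distinct edges are orthogonal, so the first sum has norm at most $\|\sum z_x^*z_x\|^{1/2}$.
Likewise, the second has norm at most $\|\sum z_xz_x^*\|^{1/2}$.
The third equals
$$\sum_{c\in V^0}(P_c\otimes1)\Big(\sum_{x\in S(c)}\lambda_x\otimes z_x\Big)(Q_c\otimes1),$$
and hence has norm at most the supremum in (\ref{eq_H}). The same applies to the fourth.
\end{proof}

Call a set $\Pi\subseteq S\times S$ \emph{thin} if, for all $c,d\in V$, the set $\Pi\cap(S(c)\times S(d))$ either has at most one point or is of the form $S(c)\times\{t\}$.

\begin{lemma}\label{l_thin}
If $\Pi$ is a finite thin set, then $\|1_\Pi\|_{\rm m}\le20$ as a multiplier of $A(\Gamma\times\Gamma)$.
\end{lemma}
\begin{proof}
Let $T\in\vn(\Gamma\times\Gamma)$ be a contraction with Fourier coefficients $T(s,t)$; thus, $\sum_{s,t}|T(s,t)|^2\le1$.
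Let $T_t\in\vn(\Gamma)$ be the slice of $T$ with Fourier coefficients $T(\cdot,t)$.
If $T$ is viewed as a matrix over $\vn(\Gamma)$, the operators $T_t$ make up each of its columns and each of its rows.
Hence $\sum_tT_t^*T_t\le1$ and $\sum_tT_tT_t^*\le1$.

Fix $c\in V$ and let $y_t=\sum_{s\in S(c)}1_\Pi(s,t)T(s,t)\lambda_s$.
Each non-zero $y_t$ is either a single term $T(s,t)\lambda_s$ or equals $1_{S(c)}\cdot T_t$.
Since $\|1_{S(c)}\|_{\rm cbm}\le1$, we obtain $\sum_ty_t^*y_t\le2$ and $\sum_ty_ty_t^*\le2$.
Every star contains at most one $t$ with $y_t\ne0$, so (\ref{eq_H}) gives
\begin{equation}\label{eq_yt}
\Big\|\sum_ty_t\otimes\lambda_t\Big\|\le4\sqrt2.
\end{equation}
Now let $z_s=\sum_t1_\Pi(s,t)T(s,t)\lambda_t$.
Every star contributes at most one term to $z_s$, so (\ref{eq_H}) with scalar coefficients gives $\|z_s\|^2\le16\sum_t|T(s,t)|^2$. Hence $\sum_s\|z_s\|^2\le16$.
The operator in (\ref{eq_yt}) is $\sum_{s\in S(c)}\lambda_s\otimes z_s$.
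A last application of (\ref{eq_H}) yields
$\|1_\Pi\cdot T\|=\|\sum_s\lambda_s\otimes z_s\|\le4+4+8\sqrt2\le20$.
\end{proof}

\section{Failure of transference}\label{s_fail}

We now specify the graph. Let $\Omega_n=\bb F_2^n$ and
$$V_n=\Omega_{n+1}\times\cdots\times\Omega_{n+12}\quad(n\ge0),\qquad S_n=\Omega_n\times\cdots\times\Omega_{n+12}\quad(n\ge1).$$
Let $V$ and $S$ be the disjoint unions of these sets.
The edge $x\in S_n$ joins the vertex $x^-\in V_{n-1}$, obtained by deleting its last coordinate, to the vertex $x^+\in V_n$, obtained by deleting its first coordinate.
The graph has no multiple edges and is bipartite, by the parity of $n$.

For $n\ge1$ and $c\in V_n$, the star $S(c)$ consists of $2^n$ edges from $S_n$ and $2^{n+13}$ edges from $S_{n+1}$.
Let $\nu_c$ and $\nu_c'$ be the uniform probability distributions on these two sets, and let $\theta_c=\nu_c'-\nu_c$.

\begin{lemma}\label{l_theta}
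The groups $F_c$ and the bijections $\iota_c$ can be chosen so that, in the group $\Gamma$ of Proposition \ref{p_group},
$\|\lambda(\theta_c)\|\le26\cdot2^{-n/4}$ for all $n\ge1$ and $c\in V_n$.
\end{lemma}
\begin{proof}
For $c\in V_0$, make any choice.
For $c\in V_n$, $n\ge1$, let $\kappa=2^{13}+1$ and $F_c=\Omega_n\times\bb Z/\kappa\bb Z$.
Let $\nu$ be the uniform distribution on the graph of a uniformly random function $\Omega_n\to\bb Z/\kappa\bb Z$, and let $\nu'$ be the uniform distribution on its complement.
For a non-trivial character $\chi$ of $F_c$, the number $\widehat\nu(\chi)$ is either zero or the mean of $2^n$ independent, centred, unimodular random variables.
Hence $\bb E|\widehat\nu(\chi)|^4\le3\cdot2^{-2n}$, and some choice of the function satisfies
$\sum_{\chi\ne1}|\widehat\nu(\chi)|^4\le3\kappa2^{-n}$.
Since $\nu+2^{13}\nu'$ is constant on $F_c$, the Fourier transform of $\nu'-\nu$ is then bounded by $2(3\kappa)^{1/4}2^{-n/4}\le26\cdot2^{-n/4}$.
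Let $\iota_c$ carry $S(c)\cap S_n$ onto this graph, and use Proposition \ref{p_group} (i).
\end{proof}

Fix this group $\Gamma$.
For a matrix $k$ indexed by a product $X\times Y$ of finite sets, let $\|k\|_{\rm op}$ be its operator norm and set $\|k\|_0=(|X||Y|)^{-1/2}\|k\|_{\rm op}$.
The quantity $\|k\|_0$ dominates the modulus of the mean of $k$.
It does not change if rows and columns are multiplied by signs, or if all rows (or all columns) are repeated equally often.
We write $\top$ for the flip of variables, applied to sets as well as functions.

\begin{lemma}\label{l_R}
For $n\ge1$ and $m\in\{n,n+1\}$, there exist a set $R_{n,m}\subseteq V_n\times S_m$ and a positive multiple $\rho_{n,m}$ of its indicator function such that:

(i) \ $\|\rho_{n,m}-1\|_0\le2^{-n}$, where $1$ is the constant function on $V_n\times S_m$;

(ii) if $\Pi_{n,m}=\bigcup_{(c,t)\in R_{n,m}}S(c)\times\{t\}$ and $N_k=\bigcup_{n\le k}(\Pi_{n,n}\cup\Pi_{n,n+1}^{\top})$, then the multipliers $1_{N_k}$ of $A(\Gamma\times\Gamma)$ satisfy $\sup_k\|1_{N_k}\|_{\rm m}<\infty$.
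\end{lemma}
\begin{proof}
For $c\in V_n$ and $t\in S_m$, let $c^\circ$ and $t^\circ$ be obtained by deleting both the first and the last coordinate.
The four deleted coordinates form an element
$$\partial(c,t)\in\Theta:=\Omega_{n+1}\times\Omega_{n+12}\times\Omega_m\times\Omega_{m+12},$$
and $|\Theta|\le2^{4n+27}$.
The vectors $c^\circ$ and $t^\circ$ range over $\bb F_2$-spaces of dimensions $10n+65$ and $11m+66$, respectively.
Identify the second space with a finite field $\bb K$, embed the first in $\bb K$, and fix an additive surjection $\pi:\bb K\to\Theta$. Set
$$R_{n,m}=\{(c,t):\partial(c,t)=\pi(c^\circ t^\circ)\},\qquad\rho_{n,m}=|\Theta|1_{R_{n,m}}.$$

(i) Summing over the non-trivial characters of $\Theta$, we have
$$\rho_{n,m}(c,t)-1=\sum_{\chi\ne1}\chi(\partial(c,t))\,\chi(\pi(c^\circ t^\circ)).$$
The first factor is the product of a sign depending on $c$ and a sign depending on $t$.
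The matrix $[\chi(\pi(xy))]_{x,y\in\bb K}$ has orthogonal rows, and hence operator norm $|\bb K|^{1/2}$.
It follows that each summand has $\|\cdot\|_0$-norm at most $2^{-(10n+65)/2}$.
Since $4n+27-(10n+65)/2\le-n$, (i) follows.

(ii) Let $d,d'\in V$, and suppose that $(c,t)\in R_{n,m}$ is such that $S(c)\times\{t\}$ meets $S(d)\times S(d')$.
Then $d'$ is an endpoint of $t$, and so it determines $t^\circ$.
Also, $d$ is equal or adjacent to $c$, and so it determines $c^\circ$.
By the definition of $R_{n,m}$, the pair $(c,t)$ is determined by $c^\circ$ and $t^\circ$.
Thus, $\Pi_{n,m}\cap(S(d)\times S(d'))=(S(c)\cap S(d))\times\{t\}$, which is a single point unless $c=d$.
Hence $\Pi_{n,m}$ is thin.

The second coordinates of $\Pi_{n,m}$ lie in $S_m$, and a star meets at most one set $S_m$ with $m$ of a given parity.
Therefore the union of the sets $\Pi_{n,n}$ over all $n\le k$ of a given parity is thin, and the same holds for the sets $\Pi_{n,n+1}$.
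So $N_k$ is the union of four sets $\Pi_1,\dots,\Pi_4$, each of which is thin or the flip of a thin set.
Since $1_{N_k}=1-\prod_j(1-1_{\Pi_j})$, Lemma \ref{l_thin} gives $\|1_{N_k}\|_{\rm m}\le1+21^4$.
\end{proof}

Set $N=\bigcup_kN_k$.
By Lemma \ref{l_R} (ii), functions supported in $N$ admit uniformly bounded finite truncations in $A(\Gamma\times\Gamma)$.
The next lemma shows that $\ah(\Gamma)$ behaves quite differently on $N$.

\begin{lemma}\label{l_flow}
There exist finitely supported functions $p_i,q_i:\Gamma\to\bb Q$ and $w_i:\Gamma\times\Gamma\to\bb R$, $i\in\bb N$, such that, with $u_i=p_i\otimes q_i$:

(i) \ \ $\|\lambda(p_i)\|\le1$, $\|\lambda(q_i)\|\le1$, and $\sum_i\|w_i\|_{\hh}<\infty$ in $\ah(\Gamma)$;

(ii) \ each $w_i$ is supported in $N$;

(iii) each point of $\Gamma\times\Gamma$ lies in the supports of only finitely many $u_i$ and $w_i$, and $\sum_iu_iw_i=0$ pointwise;

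(iv) $\sum_i\big(\sum_zu_i(z)w_i(z)\big)=1$.
\end{lemma}
\begin{proof}
Call $\|\lambda(p)\|\|\lambda(q)\|\|w\|_{\hh}$ the \emph{cost} of a pair $(p\otimes q,w)$.
After rescaling by rationals, it suffices to find pairs of finite total cost that satisfy (ii)--(iv).
For $m\in\{n,n+1\}$, let
\begin{align*}
\alpha_{n,m}(s,t)&=\frac{\rho_{n,m}(s^+,t)}{|S_n||S_m|},&&(s,t)\in S_n\times S_m,\\
\beta_{n,m}(s,t)&=\frac{\rho_{n,m}(s^-,t)}{|S_{n+1}||S_m|},&&(s,t)\in S_{n+1}\times S_m,
\end{align*}
extended by zero to $\Gamma\times\Gamma$. Both functions are supported in $\Pi_{n,m}$.
We start with the pair $(1_{S_1}\otimes1_{S_1},\alpha_{1,1})$.
At stage $n\geq 1$, we add finitely many pairs whose products sum to the four successive differences in the chain
\begin{equation}\label{eq_chain}
\alpha_{n,n},\quad\beta_{n,n},\quad\alpha_{n,n+1}^{\top},\quad\beta_{n,n+1}^{\top},\quad\alpha_{n+1,n+1}.
\end{equation}

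For the first and, after a flip, the third difference, we use the identity
$$\beta_{n,m}-\alpha_{n,m}=\sum_{(c,t)\in R_{n,m}}(\theta_c\otimes\delta_t)\Big(\frac{\rho_{n,m}(c,t)}{|V_n||S_m|}\,1_{S(c)}\otimes\delta_t\Big).$$
The mean of $\rho_{n,m}$ is at most $2$ and $\|1_{S(c)}\otimes\delta_t\|_{\hh}=1$.
By Lemma \ref{l_theta}, the pairs displayed here have total cost at most $52\cdot2^{-n/4}$.

Let $w$ be the second or the fourth difference.
Its two terms are supported on a common rectangle $S_k\times S_l$, namely $S_{n+1}\times S_n$ or $S_{n+1}\times S_{n+1}$, and we use the single pair $(1_{S_k}\otimes1_{S_l},w)$.
After multiplication by $|S_k||S_l|$, each of the two terms is within $2^{-n}$ of the constant $1$ in the norm $\|\cdot\|_0$, by Lemma \ref{l_R} (i). Hence
$$\|w\|_{\rm op}\le2\cdot2^{-n}(|S_k||S_l|)^{-1/2}.$$
We have $\|w\|_{\hh}\le\|w\|_{\rm op}$. Indeed, if $\sum_ja_j\otimes b_j\in\vn_{\eh}(\Gamma)$ then, since $\delta_e$ is a trace vector,
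\begin{align*}
\Big|\Big\langle\sum_ja_j\otimes b_j,w\Big\rangle\Big|&\le\|w\|_{\rm op}\sum_j\|a_j\delta_e\|_2\|b_j\delta_e\|_2\\
&\le\|w\|_{\rm op}\Big\|\sum_ja_ja_j^*\Big\|^{\frac12}\Big\|\sum_jb_j^*b_j\Big\|^{\frac12}.
\end{align*}
A star contains at most $2^{k+12}\le|S_k|^{1/2}$ points of $S_k$, so (\ref{eq_H}) gives $\|\lambda(1_{S_k})\|\le4|S_k|^{1/2}$, and likewise for $S_l$.
The cost of this pair is therefore at most $32\cdot2^{-n}$.

The total cost is thus finite, and (ii) holds by construction.
The pairs of stage $n$ are supported in $(S_n\cup S_{n+1})\times(S_n\cup S_{n+1})$.
By (\ref{eq_chain}), the products of all pairs up to stage $n$ sum to $\alpha_{n+1,n+1}$.
These functions eventually vanish at any given point, which gives (iii).
The sum of the values of $\alpha_{n,n}$ is the mean of $\rho_{n,n}$, which tends to $1$; this gives (iv).
\end{proof}

\begin{theorem}\label{th_fail}
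The second countable locally compact group $G=\Gamma\times\Gamma\times L$ contains a clopen set $E$ such that $E$ is a set of spectral synthesis for $A(G)$, while $E^{\sharp}$ is not a set of spectral synthesis for $\ah(G)$.
\end{theorem}
\begin{proof}
Let $u_i=p_i\otimes q_i$ and $w_i$ be as in Lemma \ref{l_flow}, and let $M=\sum_i\|w_i\|_{\hh}$.
Apply Lemma \ref{l_riesz} with $Z=\Gamma\times\Gamma$ and numbers $\epsilon_z$ such that $\epsilon:=\sum_z\epsilon_z<1/M$.
The function
$$\varphi(s,t,l)=\sum_iw_i(s,t)f_i(l),\qquad(s,t,l)\in G,$$
is locally constant. Let $E$ be its zero set; then $E$ is clopen and $G\setminus E\subseteq N\times L$.

\medskip

{\it Step 1.} $E$ is a set of spectral synthesis.

\medskip

If $\psi\in A(\Gamma\times\Gamma)$ is finitely supported, then the sequence $(1_{N_k}\psi)_k$ is eventually constant.
By Lemma \ref{l_R} (ii) and density, it converges in norm for every $\psi\in A(\Gamma\times\Gamma)$, necessarily to $1_N\psi$.
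Let $h\in I(E)$. Each coefficient $h_\chi$ in (\ref{eq_l1}) is supported in $N$, and so $1_{N_k}h_\chi\to h_\chi$.
By dominated convergence, $1_{N_k\times L}h\to h$ in $A(G)$.
These functions have compact support disjoint from $E$; thus, $h\in J(E)$.

\medskip

{\it Step 2.} $E^{\sharp}$ is not a set of spectral synthesis.

\medskip

For $\chi\in\widehat L$, define complete contractions $j_\chi,j_\chi':A(\Gamma)\to A(G)$ by
$j_\chi(\psi)=\psi\otimes\delta_e\otimes\chi$ and $j_\chi'(\psi)=\delta_e\otimes\psi\otimes\chi$. Then
$$W=\sum_i\frac1{|X_i|}\sum_{\chi\in X_i}(j_\chi\otimes j_\chi')(w_i)$$
is an element of $\ah(G)$ of norm at most $M$. We have
$$W\big((s,e,l),(e,t,l')\big)=\varphi(s,t,ll'),$$
and $W$ vanishes at all points that are not of this form.
Since $(s,e,l)(e,t,l')=(s,t,ll')$, it follows that $W\in I(E^{\sharp})$.

The operators $e_\chi=\lambda(\overline\chi)$, $\chi\in\widehat L$, are pairwise orthogonal projections in $\vn(L)$.
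As the sets $X_i$ are disjoint, Lemma \ref{l_flow} (i) shows that
$$U=\sum_i\sum_{\chi\in X_i}\big(\lambda(p_i)\otimes1\otimes e_\chi\big)\otimes\big(1\otimes\lambda(q_i)\otimes e_\chi\big)$$
is an element of $\vn_{\eh}(G)$ of norm at most $1$.
For $v\in\ah(G)$ and $z=(s,t)\in Z$, let
$$v^z(l)=\int_Lv\big((s,e,k),(e,t,k^{-1}l)\big)\,dk=\int_L\hat v_{(s,e,k)}(s,t,l)\,dk,\qquad l\in L.$$
By (F4), $v^z\in A(L)$ and $\|v^z\|_A\le\|v\|_{\hh}$.
The coefficient $(v^z)_\chi$ is the pairing of $v$ with $(\lambda_s\otimes1\otimes e_\chi)\otimes(1\otimes\lambda_t\otimes e_\chi)$, as one checks on elementary tensors. Hence
\begin{equation}\label{eq_U}
\langle U,v\rangle=\sum_i\sum_{z\in Z}u_i(z)\sum_{\chi\in X_i}(v^z)_\chi.
\end{equation}
Since $W^z=\sum_iw_i(z)f_i$, Lemma \ref{l_flow} (iv) gives $\langle U,W\rangle=1$.

Now let $v\in I^c(E^{\sharp})$.
Then $v^z=0$ for all but finitely many $z$, so the sums in (\ref{eq_U}) are finite and may be interchanged.
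Moreover, $v^z$ vanishes at every $l$ with $(z,l)\in E$, that is, on the zero set of $\sum_iw_i(z)f_i$.
By Lemma \ref{l_riesz},
$$|\langle U,v\rangle|\le\sum_{z\in Z}\epsilon_z\|v^z\|_A\le\epsilon\|v\|_{\hh}.$$
By continuity, $|\langle U,v\rangle|\le\epsilon\|v\|_{\hh}$ for all $v\in J(E^{\sharp})$.
As $\epsilon\|W\|_{\hh}<1=\langle U,W\rangle$, we conclude that $W\in I(E^{\sharp})\setminus J(E^{\sharp})$.
\end{proof}

\noindent{\bf Remark.}
Theorem \ref{th_fail} and Corollary \ref{c_sl3} show, respectively, that the implications (i)$\Rightarrow$(ii) and (ii)$\Rightarrow$(iii) of Theorem \ref{th_tr} cannot be reversed.
Thus, (\ref{eq_main}) accounts for all implications between the four conditions that are valid for every locally compact group.
Both counterexamples use the compact factor $L$, and we have not settled the following.

\begin{question}
Can the group in Theorem \ref{th_fail} be chosen to be discrete?
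\end{question}

\begin{thebibliography}{99}

\bibitem{att}
{\sc M. Alaghmandan, I. G. Todorov and L. Turowska},
{\it Completely bounded bimodule maps and spectral synthesis},
{\rm arXiv:1701.00258}.

\bibitem{att2}
{\sc M. Alaghmandan, I. G. Todorov and L. Turowska},
{\it Completely bounded maps and invariant subspaces},
{\rm arXiv:1709.00118}.

\bibitem{aek}
{\sc M. Anoussis, G. K. Eleftherakis and A. Katavolos},
{\it Synthetic properties of locally compact groups: preservation and transference},
{\rm arXiv:2111.12005}.

\bibitem{a}
{\sc W. B. Arveson},
{\it Operator algebras and invariant subspaces},
{\rm Ann. Math. (2) 100 (1974), 433-532}.

\bibitem{buch}
{\sc A. Buchholz},
{\it Norm of convolution by operator-valued functions on free groups},
{\rm Proc. Amer. Math. Soc. 127 (1999), 1671-1682}.

\bibitem{ch}
{\sc J. de Canni\`ere and U. Haagerup},
{\it Multipliers of the Fourier algebras of some simple Lie groups and their discrete subgroups},
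{\rm Amer. J. Math. 107 (1985), 455-500}.

\bibitem{daws}
{\sc M. Daws},
{\it Multipliers, self-induced and dual Banach algebras},
{\rm Dissertationes Math. 470 (2010), 62pp}.

\bibitem{drury}
{\sc S. W. Drury},
{\it Sur les ensembles de Sidon},
{\rm C. R. Acad. Sci. Paris S\'er. A 271 (1970), 162-163}.

\bibitem{er}
{\sc E. G. Effros and Z.-J. Ruan},
{\it Operator space tensor products and Hopf convolution algebras},
{\rm J. Operator Theory 50 (2003), 131-156}.

\bibitem{enflo}
{\sc P. Enflo},
{\it A counterexample to the approximation problem in Banach spaces},
{\rm Acta Math. 130 (1973), 309-317}.

\bibitem{eymard}
{\sc P. Eymard},
{\it L'alg\`ebre de Fourier d'un groupe localement compact},
{\rm Bull. Soc. Math. France 92 (1964), 181-236}.

\bibitem{hk}
{\sc U. Haagerup and J. Kraus},
{\it Approximation properties for group C*-algebras and group von Neumann algebras},
{\rm Trans. Amer. Math. Soc. 344 (1994), 667-699}.

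\bibitem{hp}
{\sc U. Haagerup and G. Pisier},
{\it Bounded linear operators between C*-algebras},
{\rm Duke Math. J. 71 (1993), 889-925}.

\bibitem{ks}
{\sc Kanupriya and N. Shravan Kumar},
{\it Spectral synthesis in multidimensional Fourier algebras},
{\rm arXiv:2501.04349}.

\bibitem{lds}
{\sc V. Lafforgue and M. de la Salle},
{\it Noncommutative $L^p$-spaces without the completely bounded approximation property},
{\rm Duke Math. J. 160 (2011), 71-116}.

\bibitem{lt}
{\sc J. Ludwig and L. Turowska},
{\it On the connection between sets of operator synthesis and sets of spectral synthesis for locally compact groups},
{\rm J. Funct. Anal. 233 (2006), 206-227}.

\bibitem{schwartz}
{\sc L. Schwartz},
{\it Sur une propri\'et\'e de synth\`ese spectrale dans les groupes non compacts},
{\rm C. R. Acad. Sci. Paris 227 (1948), 424-426}.

\bibitem{serre}
{\sc J.-P. Serre},
{\it Trees},
{\rm Springer-Verlag, 1980}.

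\bibitem{st}
{\sc N. Spronk and L. Turowska},
{\it Spectral synthesis and operator synthesis for compact groups},
{\rm J. London Math. Soc. (2) 66 (2002), 361-376}.

\bibitem{var}
{\sc N. Th. Varopoulos},
{\it Tensor algebras and harmonic analysis},
{\rm Acta Math. 119 (1967), 51-112}.

\bibitem{sl3}
{\it The reduced group C*-algebra of $\mathrm{SL}_3(\bb Z)$ does not have the approximation property},
{\rm preprint, arXiv:2612.26699}.

\end{thebibliography}

\end{document}
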